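# Large-data scattering and energy quantization for equivariant Einstein–wave maps in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the equivariant Einstein–wave map system in 2+1 dimensions, we show that the energy which concentrates at a singularity, or is never radiated, is a finite sum of energies of harmonic spheres. If the sum is empty, the solution is global, is geodesically complete, and scatters. This gives scattering for arbitrarily large data when the target is the hyperbolic plane, removes the Grillakis condition from the global regularity theorem, and gives a threshold theorem for the sphere.

## 1. Introduction

### 1.1 The system

Fix $\kappa>0$, an integer $k\ge1$, and a smooth odd function $g$ whose zeros are simple, with
$$g'(0)=k,\qquad G(s):=\int_0^s|g|\to\infty\quad(s\to\infty).$$
We study maps $(t,r,\theta)\mapsto(\phi(t,r),k\theta)$ into the surface $d\phi^2+k^{-2}g(\phi)^2d\vartheta^2$, coupled by Einstein's equations to the metric
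$$\mathbf g=\mu^{-2}(-c^2dt^2+dr^2)+r^2d\theta^2 .$$
The hyperbolic plane corresponds to $g=k\sinh$ and the sphere to $g=k\sin$. Write $g=g(\phi)$, $\mu=1-\kappa M$ and $f=g^2/(\mu^2r)$. The equations (see [1]) are
$$\phi_t=c\Pi,\qquad (r\Pi)_t=(cr\phi_r)_r-\frac{c\,gg'}{\mu^2r},\tag{1}$$
$$c_r=-\kappa cf,\qquad M_r=\tfrac\mu2\big(r\Pi^2+r\phi_r^2+f\big),\qquad M_t=c\mu r\Pi\phi_r,\tag{2}$$
with $c=\mu=1$ on the axis. The energy inside radius $r$ is $2\pi M$.

Data are **admissible** if $(\phi,\Pi)e^{ik\theta}$ is smooth on $\mathbb R^2$ and the constraint for $M$ has a global solution with $E:=\lim_{r\to\infty}M<1/\kappa$. This says that the deficit angle is less than $2\pi$. No further decay is assumed. Let $[0,t_+)$ be the maximal interval of smooth existence (Lemma 5).

Let $u$ and $v$ be constant on outgoing and ingoing radial light rays respectively, with $v=-u=r$ at $t=0$ and $u=v$ on the axis. Put $T=(u+v)/2$ and $R=(v-u)/2$. Let $v_*\le\infty$ be the supremum of $v$ on the axis. The following limits exist by monotonicity:
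$$m(u)=\lim_{v\uparrow v_*}M(u,v),\qquad M_*=\lim_{u\uparrow v_*}m(u).$$
If $t_+=\infty$, then $m$ is the Bondi energy, and we set $\tau(t)=t$. If $t_+<\infty$, then $M_*$ is the energy concentrating at the singularity, and we set $\tau(t)=t_+-t$.

### 1.2 Previous results

The best large-data result is due to Andersson, Gudapati and Szeftel [1]. Under the Grillakis condition $sg'(s)+g(s)>0$ for $s>0$, their theorem gives global regularity and geodesic completeness of the 2+1 spacetime. It does not determine the behaviour of the field as $t\to\infty$.

Scattering was known for small data. Dodson and Gudapati [6] proved it for two reduced systems, and Gudapati [8] for the full system. Huneau [9] proved small-data stability for the vacuum case without equivariance.

For $k=0$ the wave map decouples from gravity, and large data were treated in [2]. Without gravity, the threshold theorem and soliton resolution for equivariant wave maps are known [4, 5, 10, 11].

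### 1.3 New results

A **bubble** is a nonconstant static solution $(Q,\bar\mu)$ on $0<r<\infty$ of
$$\bar\mu\, r|Q'|=|g(Q)|,\qquad \bar\mu'=-\kappa|g(Q)Q'|,$$
with $Q$ running monotonically between consecutive zeros $\ell,\ell'$ of $g$. Its energy is $E(Q)=|G(\ell)-G(\ell')|$.

**Theorem 1 (quantization).** *For all admissible data there are $J\ge0$, times $t_n\to t_+$, scales $r_n^1\ll\dots\ll r_n^J\ll\tau(t_n)$ and bubbles $(Q_j,\bar\mu_j)$ such that*
$$(\phi,\,r_n^j\Pi,\,\mu)(t_n,r_n^j\,\cdot)\to(Q_j,0,\bar\mu_j)\quad\text{in }(H^1\times L^2\times C^0)_{\rm loc}(0,\infty),$$
*and $M_*=\sum_{j=1}^JE(Q_j)$.*

**Theorem 2 (scattering).** *Suppose $M_*=0$. Then $t_+=\infty$, and the following hold.*

*(i) There is a finite-energy solution $\phi_{\rm lin}$ of $(\partial_T^2-\partial_R^2-R^{-1}\partial_R+k^2R^{-2})\phi_{\rm lin}=0$ such that $e=\phi-\phi_{\rm lin}$ satisfies*
$$\int_0^\infty\big(e_T^2+e_R^2+R^{-2}e^2\big)R\,dR\to0\qquad(T\to\infty).$$

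*(ii) We have $\mathbf g=\Omega^2(-dT^2+dR^2)+r^2d\theta^2$, where $\Omega\to1$ and $r/R\to1$ as $u\to\infty$, uniformly in $v$.*

*(iii) If the data $(\phi,\Pi)$ have compact support, then for every $\varepsilon>0$*
$$|\phi|\lesssim(1+v)^{-1/2}(1+|u|)^{-1+\varepsilon},\qquad m(u)\lesssim u^{-3+\varepsilon}\quad(u\ge1).$$

*(iv) The metric $\mathbf g$ is future causally geodesically complete.*

**Corollary 3.** *The conclusions of Theorem 2 hold in each of the following cases.*

*(a) $g>0$ on $(0,\infty)$, and the data are arbitrary admissible data.*

*(b) $g$ has a first positive zero $\ell_1$, initially $\phi\to0$ at infinity, and $E<2G(\ell_1)$.*

Case (a) contains every target of [1]. For the sphere, Theorem 1 gives $M_*\in2k\mathbb Z$. If moreover $\kappa\ge1/(4k)$, then (b) covers all admissible data with $\phi\to0$ at infinity.

Now take $g=k\sinh$ and $\kappa=\frac12$, and write the target metric as $4d\gamma^2+e^{-4\gamma}d\omega^2$. By Moncrief's reduction [12],
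$$\bar{\mathbf g}=e^{-2\gamma}\mathbf g+e^{2\gamma}(dx^3+\mathsf A)^2,\qquad d\mathsf A=e^{-4\gamma}*_{\mathbf g}d\omega,$$
solves the 3+1 vacuum equations. Its geodesics project to accelerated curves of $\mathbf g$, so its completeness needs a separate argument.

**Theorem 4.** *For all admissible data, $\bar{\mathbf g}$ is future causally geodesically complete.*

The convergence to bubbles in Theorem 1 is proved only along a sequence of times. We do not construct solutions with $J\ge1$.

### 1.4 Method

The key idea is taken from Nahas [13], who studied radial wave maps on flat space. He runs Struwe's bubbling argument [15] at $t=\infty$: energy that stays inside the light cone must rescale to a static map, so the Bondi energy decays if there is none.

Here the metric is an unknown, and it does not become flat at the scale of a bubble. The argument still works because the gravitational terms cancel in the momentum identity (10), and because $M$ is monotone.

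Lemma 6 is a version of the characteristic estimate of [3, 14]. The multiplier $gg'$, used to exclude energy between bubbles, comes from Jia and Kenig [11]. Morawetz estimates for small solutions of this system appear in [6, 8].

## 2. Preliminaries

Implicit constants may depend on $g$, $\kappa$ and the solution.

If $c$ is extended evenly in $r$, then $u(t,r)=v(t,-r)$. So $T$ is even and $R$ is odd in $r$, and $(T,Re^{i\theta})$ are smooth coordinates. Let $\mathcal D$ be the image of $\{0\le t<t_+,\ r\ge0\}$ in the $(u,v)$ plane. It contains the causal past of each of its points.

Put $a=r_v>0$ and $b=-r_u>0$. Then
$$dr=a\,dv-b\,du,\qquad c\,dt=a\,dv+b\,du,\qquad \Omega^2=4ab/\mu^2 .$$
We have $a=b=\frac12$ initially and $a=b$ on the axis. The equations become
$$\partial_u\log a=\kappa bf,\qquad \partial_v\log b=-\kappa af,\tag{3}$$
$$M_v=\frac\mu2\Big(\frac{r\phi_v^2}a+af\Big),\qquad -M_u=\frac\mu2\Big(\frac{r\phi_u^2}b+bf\Big),\tag{4}$$
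$$\phi_{uv}+\frac{a\phi_u-b\phi_v}{2r}+\frac{ab\,gg'}{\mu^2r^2}=0.\tag{5}$$

By (4), $0\le M\le E$. Also $|\partial_rG(\phi)|\le M_r$, so $|G(\phi)|\le M$. By (2)–(4),
$$|\partial_r\log c|\lesssim M_r,\qquad |\partial_u\log a|\lesssim|M_u|,\qquad |\partial_v\log b|\lesssim M_v .$$
Integrating gives, for some $c_0>0$,
$$\mu\simeq a\simeq b\simeq1,\quad c_0\le c\le1,\quad r\simeq R,\quad t\simeq T,\quad|\phi|\lesssim1.\tag{6}$$
Equations (4) and (5) now give
$$|\partial_vG(\phi)|\le M_v,\qquad|\partial_vg^2|\lesssim M_v,\qquad|\partial_v(\sqrt r\,\phi_u)|\lesssim M_v^{1/2}/r .\tag{7}$$
The same bounds hold with $u$ and $v$ exchanged and $|M_u|$ in place of $M_v$.

By (3) and (5), $\psi=\sqrt r\,\phi$ satisfies an equation without first-order terms:
$$4\psi_{uv}+\frac{\Lambda}{R^2}\psi=0,\qquad \Lambda=\frac{4abR^2}{r^2}\Big(\frac{gg'}{\mu^2\phi}-\frac14-\frac{\kappa g^2}{2\mu^2}\Big).\tag{8}$$
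The function $\Lambda$ is bounded, and equals $\Lambda_0=k^2-\frac14$ on the axis. Put $z=R^{-1/2}\psi$ and $Z=ze^{ik\theta}$. Then $Z$ is smooth and solves the flat wave equation
$$(\partial_T^2-\Delta)Z=(\Lambda_0-\Lambda)R^{-2}Z.\tag{9}$$

**Lemma 5.** *Admissible data have a unique maximal smooth solution on $[0,t_+)\times\mathbb R^2$. If $t_+<\infty$, then $|\Pi|+|\phi_r|$ is unbounded on $\{r\le r_0\}$ for every $r_0>0$.*

*Proof.* We reduce to standard symmetric hyperbolic theory. The pair $(U,P)=(\phi,\Pi)e^{ik\theta}$ satisfies
$$U_t=cP,\qquad P_t=\operatorname{div}(c\nabla U)-cVU,\qquad V=r^{-2}\Big(\frac{gg'}{\mu^2\phi}-k^2\Big).$$
The operator $\mathcal AF(x)=\int_0^1F(sx)s\,ds$ is bounded on $L^\infty$ and on every $H^j$ of a centred disc. We have
$$\phi^2/r^2=\tfrac2k\mathcal A(\det\nabla U),\qquad \Pi^2+\phi_r^2=|P|^2+|\nabla U|^2-k^2\phi^2/r^2 .$$
With $I=\kappa r^2\mathcal A(\Pi^2+\phi_r^2)$, the radial equations in (2) integrate to
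$$\mu^2=e^{-I}\big(1-\kappa r^2\mathcal A(e^Ig^2/r^2)\big),\qquad\log c=-\kappa r^2\mathcal A(f/r),$$
and $\nabla c=-\kappa cxf/r$. The functions $g^2/\phi^2$ and $(gg'/\phi-k^2)/\phi^2$ are smooth in $|U|^2$. Hence $c$, $\nabla c$ and $V$ obey Moser estimates in $H^j$ in terms of $(U,P,\nabla U)$, with no loss of derivatives.

Since $c\le1$, the usual energy iteration gives a unique smooth local solution in each cone $\{r\le\rho-t\}$. The last equation in (2) holds, because $D=\mu(M_t-c\mu r\Pi\phi_r)$ vanishes on the axis and solves $D_r=-\kappa r(\Pi^2+\phi_r^2)D$. Thus (6) holds, and the solution continues as long as $|\Pi|+|\phi_r|$ is bounded.

On $r\ge r_0$ we have $(\partial_t\mp c\partial_r)(\Pi\pm\phi_r)=O_{r_0}(1+|\Pi|+|\phi_r|)$. By Gronwall's inequality, a bound on $r\le r_0$ gives a bound in every cone. This proves both assertions. ∎

If $t_+=\infty$, then $v_*=\infty$ and $\mathcal D=\{T,R\ge0\}$. If $t_+<\infty$, then $v_*<\infty$ and $u<v_*$ in $\mathcal D$. In that case the ray $v=v_*$ is the limit of ingoing rays reaching the axis just before $t_+$, so $c_0\tau\le r\le\tau$ on it.

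## 3. Quantization

### 3.1 No energy at the self-similar scale

**Lemma 6.** *Let $\lambda_0=c_0/2$. For $0<\lambda\le\lambda_0$, the value of $M$ at $r=\lambda\tau(t)$ tends to $M_*$ as $t\to t_+$.*

*Proof.* Consider a rectangle $[u_0,u_1]\times[v_0,v_1]\subset\mathcal D$ away from the axis. Put
$$\eta=2M(u_0,v_1)-M(u_0,v_0)-M(u_1,v_1)+g^2(u_0,v_1),$$
$$D(u)=M(u_0,v_1)-M(u,v_0).$$
By monotonicity, $\int_{v_0}^{v_1}M_v(u,v)\,dv\le D(u)$. So (7) and Cauchy–Schwarz give
$$r\phi_u^2(u,v_0)\lesssim r\phi_u^2(u,v_1)+\frac{D(u)}{r(u,v_0)},\qquad g^2(u,v_0)\lesssim\eta+D(u).$$
Hence $D'(u)\lesssim|M_u(u,v_1)|+(\eta+D(u))/r(u,v_0)$, with $D(u_0)\le\eta$. Apply Gronwall's inequality, and repeat the argument with the two null directions exchanged. This gives
$$M(u_0,v_1)-M(u_1,v_0)\le C\eta\left(\frac{\min\{r(u_0,v_0),\,r(u_1,v_1)\}}{r(u_1,v_0)}\right)^C .$$

Let $(u_1,v_0)$ be the point $r=\lambda\tau(t)$ at time $t$. By (6), $u_1<v_0<v_*$, and $u_1\to v_*$ as $t\to t_+$. Fix $u_0\ge0$ and let $v_1\uparrow v_*$. The ratio above is $O(1/\lambda)$: indeed $r(u_0,v_0)\lesssim t$ if $t_+=\infty$, and $r(u_1,v_*)\le\tau(t)$ otherwise. Therefore
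$$\limsup_{t\to t_+}\big(m(u_0)-M(u_1,v_0)\big)\le C_\lambda\big(m(u_0)-M_*+g^2(u_0,v_*)\big).$$

Along any radial light ray, $g^2$ has bounded variation and $g^2/r$ is integrable. So $g^2(u_0,\infty)=0$ if $t_+=\infty$, and $g^2(u_0,v_*)\to0$ as $u_0\uparrow v_*$ otherwise. Letting $u_0\uparrow v_*$ gives $\liminf M(u_1,v_0)\ge M_*$. The upper bound follows from $M(u_1,v_0)\le m(u_1)$. ∎

### 3.2 Choice of times

Until the end of the proof of Theorem 1, functions have arguments $(t,r)$.

By (2), $(c/\mu^2)_r=\kappa r(\Pi^2+\phi_r^2)\,c/\mu^2$. Differentiate $r\Pi\phi_r$ in $t$, using this relation and $c_r=-\kappa cf$. The terms containing $\kappa$ cancel, leaving
$$(r\Pi\phi_r)_t=\partial_r\big[\tfrac c2(r\Pi^2+r\phi_r^2-f)\big]+\tfrac c2\big(\phi_r^2-\Pi^2-f/r\big).\tag{10}$$
Multiplying by $r$ gives
$$(r^2\Pi\phi_r)_t=\partial_r\big[\tfrac c2(r^2\Pi^2+r^2\phi_r^2-g^2/\mu^2)\big]-cr\Pi^2.\tag{11}$$
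For any $h=h(\phi)$, equation (1) gives
$$(r\Pi h)_t=(cr\phi_rh)_r+crh'(\Pi^2-\phi_r^2)-\frac{c\,h\,gg'}{\mu^2r}.\tag{12}$$

Choose intervals $I_n=\{t:\tau_n\le\tau(t)\le4\tau_n\}$ tending to $t_+$, and let $I_n'$ be the middle third of $I_n$. Put $\rho_n=\lambda_0\tau_n$ and $h=gg'$, and define
$$K_n(t)=\int_0^{\rho_n}r\Pi^2dr,\qquad H_n(t)=\int_0^{\rho_n}c\Big(rh'\phi_r^2+\frac{h^2}{\mu^2r}\Big)dr .$$
Both are uniformly bounded. By Lemma 6, for every $\lambda\in(0,1)$,
$$\sup_{t\in I_n}\big[M(t,\rho_n)-M(t,\lambda\rho_n)\big]\to0.\tag{13}$$
Consequently $\sup_{I_n}\tau_n^{-1}\int_0^{\rho_n}rM_r\,dr\to0$.

Take a cutoff $\chi$ that equals 1 on $[0,\frac12]$ and vanishes on $[1,\infty)$. Multiply (11) and (12) by $\chi(r/\rho_n)$, integrate in $r$, and average in $t$. The time boundary terms tend to zero, because $|r^2\Pi\phi_r|+|r\Pi h|\lesssim rM_r$. The cutoff errors tend to zero by (13). So (11) shows that the mean of $K_n$ on $I_n$ tends to zero. Then (12) shows the same for the mean of $H_n$ on $I_n'$.

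By the weak maximal inequality, the maximal function of $K_n1_{I_n}$ is $o(1)$ outside a set of measure $o(\tau_n)$. Since $H_n$ is bounded, we can choose $t_n\in I_n'$ with
$$\sup_{0<s\le\tau_n}\frac1s\int_{t_n-s}^{t_n+s}K_n\,dt\to0,\qquad\limsup H_n(t_n)\le0.\tag{14}$$
In particular $K_n(t_n)\to0$.

### 3.3 Compactness

**Lemma 7.** *Let $r_n/\tau_n\to0$. Along a subsequence,*
$$(\phi,\,r_n\Pi,\,\mu)(t_n,r_n\cdot)\to(Q,0,\bar\mu)$$
*in the topology of Theorem 1, and $c(t_n,r_n\cdot)/c(t_n,r_n)\to\bar c$ locally uniformly. Either $Q$ is a constant zero of $g$, or $(Q,\bar\mu)$ is a bubble. Moreover,*
$$\int_0^\infty\bar c\Big(rh'(Q)Q'^2+\frac{h(Q)^2}{\bar\mu^2r}\Big)dr=0.\tag{15}$$

*Proof.* Rescale the radius by $r_n$. Define a new time $s$ by $ds=c(t,r_n)\,dt/r_n$, with $s=0$ at $t_n$. We obtain solutions $(\phi_n,\Pi_n,\mu_n,c_n)$ of (1)–(2), now normalized by $c_n(s,1)=1$. By (14), $\Pi_n\to0$ in $L^2_{\rm loc}(\mathbb R\times(0,\infty))$.

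By the energy bound, the $\phi_n$ are locally equicontinuous. Passing to a subsequence, they converge locally uniformly, and weakly in $H^1_{\rm loc}$, to a function $Q(r)$. By (2), $\mu_n$ is bounded in $BV_{\rm loc}$ and $\partial_s\mu_n\to0$ in $L^1_{\rm loc}$. So we may assume $\mu_n\to\bar\mu(r)$ a.e. It follows that, boundedly and a.e.,
$$c_n\to\bar c(r)=\exp\Big(-\kappa\int_1^r\frac{g(Q)^2}{\bar\mu^2}\frac{dr'}{r'}\Big).$$

Test the wave equation with $\zeta\cdot(\phi_n-Q)$, where $\zeta\ge0$ is a spacetime test function. This gives
$$\iint\zeta c_nr\,\partial_r\phi_n\,\partial_r(\phi_n-Q)\to0 .$$
By weak convergence, the same holds with the factor $\partial_r\phi_n$ replaced by $Q'$. Hence $\partial_r\phi_n\to Q'$ strongly in $L^2_{\rm loc}$.

We may now pass to the limit in (1), (2) and (11). The limit solves the static equations, so it is smooth. By (11), $\bar c\,(r^2Q'^2-g(Q)^2/\bar\mu^2)$ is constant. It is integrable against $dr/r$, so it is zero. Thus $\bar\mu r|Q'|=|g(Q)|$, and the energy density is $|g(Q)Q'|$.

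If $g(Q)$ vanishes somewhere, Gronwall's inequality shows that $Q$ is constant. Otherwise $Q$ is strictly monotone. Its limits are zeros of $g$ because $\int g(Q)^2dr/r<\infty$, so it is a bubble. Integrating the static form of (12) gives (15), since $rQ'\to0$ at both ends.

It remains to prove convergence at $s=0$. By (2), $|\partial_s\mu_n|\le-c_n\partial_r\mu_n$. Hence
$$\mu_n(s,r+\varepsilon)\le\mu_n(0,r)\le\mu_n(s,r-\varepsilon)\qquad(|s|\le\varepsilon/C).$$
Since $\bar\mu$ is continuous and $\mu_n(0,\cdot)$ is monotone, $\mu_n(0,\cdot)\to\bar\mu$ locally uniformly. The same follows for $c_n(0,\cdot)$. The constraint (2) then gives, at $s=0$,
$$\int_{r_1}^{r_2}\mu_nr\big(\Pi_n^2+(\partial_r\phi_n)^2\big)dr\to\int_{r_1}^{r_2}\bar\mu rQ'^2dr .$$
Together with $\partial_r\phi_n(0,\cdot)\rightharpoonup Q'$, this gives strong convergence. ∎

### 3.4 Proofs of Theorem 1 and Corollary 3

The zeros of $g$ are simple and $\phi$ is bounded. So there is $\varepsilon_0>0$ such that the integrand of $H_n$ is $\gtrsim r\phi_r^2+g^2/r$ wherever $|g|\le\varepsilon_0$.

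Consider, along subsequences, families $r_n^1\ll\dots\ll r_n^J\le\rho_n$ with $|g(\phi(t_n,r_n^j))|\ge\varepsilon_0$. On any interval $[r,2r]$ we have $\sup g^2\lesssim M(t,2r)-M(t,r)$. So (13) forces $r_n^J\ll\tau_n$.

By Lemma 7, each scale carries a bubble $Q_j$. Only finitely many zeros of $g$ are in range, so the bubble energies are bounded below. Their sum is at most $E$, so $J$ is bounded. Choose a family with $J$ maximal, possibly $J=0$.

For large $L$, and then large $n$, we have $|g|<\varepsilon_0$ on
$$S_{n,L}=[0,\rho_n]\setminus\bigcup_j[r_n^j/L,\,Lr_n^j].$$
Otherwise a diagonal argument would produce another scale.

By Lemma 7 and (15), the removed intervals contribute $o(1)$ to $H_n(t_n)$, as $n\to\infty$ and then $L\to\infty$. So (14) gives
$$\lim_{L\to\infty}\limsup_{n\to\infty}\int_{S_{n,L}}M_r(t_n,r)\,dr=0 .$$
By Lemma 6, $M_*=\lim M(t_n,\rho_n)=\sum_jE(Q_j)$. This proves Theorem 1.

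For Corollary 3 it suffices to show $J=0$. In case (a) there are no bubbles. In case (b), follow the ingoing ray from any point back to $t=0$, and then follow the initial slice to infinity. By (7), $|G(\phi)|\le E-M$. Since also $|G(\phi)|\le M$, we get $|G(\phi)|\le E/2<G(\ell_1)$. Every bubble has $\sup|G(Q)|\ge G(\ell_1)$, so $J=0$. ∎

## 4. Global regularity when $M_*=0$

**Lemma 8.** *Let $0<\delta<\frac12$. Suppose $F=F_0(T,R)e^{ik\theta}$ vanishes for sufficiently negative $T$, and let $\mathsf Z$ be the retarded solution of $(\partial_T^2-\Delta)\mathsf Z=F$. If $|F|\le R^{\delta-2}$ in the past of the circle $\{T=T_0,\,R=R_0\}$, then $|\mathsf Z|\le C_\delta R_0^\delta$ on that circle.*

*Proof.* By scaling, take $R_0=1$. Let $|x|=1$, and let $x'$ be the rotation of $x$ by $\pi/k$. Then $2\mathsf Z(T_0,x)=\mathsf Z(T_0,x)-\mathsf Z(T_0,x')$.

The fundamental solution at distance $d$ is $\mathsf E(s,d)=(2\pi)^{-1}(s^2-d^2)^{-1/2}1_{s>d}$. For $d_1\le d_2$, direct integration gives
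$$2\pi\int_0^\infty|\mathsf E(s,d_1)-\mathsf E(s,d_2)|\,ds=2\operatorname{arccosh}\frac{d_2}{d_1}-\log\frac{d_2}{d_1}.$$
Take $\{d_1,d_2\}=\{|x-y|,|x'-y|\}$. As a function of $y$, the right side has only logarithmic singularities, at $x$ and $x'$, and is $O(|y|^{-1/2})$ at infinity. It is therefore integrable against $|y|^{\delta-2}dy$. ∎

Suppose that $M_*=0$ and $t_+<\infty$. We derive a contradiction. Fix $\delta=2/5$ and work in $\mathcal D\cap\{v\le v_*+1\}$.

Each supremum below is first taken over $t\le t'<t_+$, where it is finite. The resulting bounds do not depend on $t'$. The free evolutions of the data of $Z$ and $Z_T$ are smooth and equivariant, hence $O(R)$.

**Step 1: a Hölder bound.** For $u\ge u_0$, (3) and (4) give
$$M(u,v)+|\log a(u,v)-\log a(u_0,v)|\lesssim M(u_0,v).$$
As $v\to v_*$ the right side tends to $m(u_0)$, which is arbitrarily small. So, as $(u,v)\to(v_*,v_*)$, we have $M\to0$ and $\phi\to0$, and $a$ has a limit $a_*$. Integrating from the axis gives $b\to a_*$ and $r/R\to2a_*$.

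The solution is smooth near all earlier points of the axis. Hence $\Lambda\to\Lambda_0$ uniformly as $R\to0$. By (9) and Lemma 8, for every $\varepsilon>0$,
$$\sup R^{-\delta}|Z|\le C_\varepsilon+C\varepsilon\sup R^{-\delta}|Z| .$$
Thus $|\phi|\simeq|Z|\lesssim R^\delta$.

**Step 2: outgoing derivatives.** By (8), $|\psi_{uv}|\lesssim R^{\delta-3/2}$. Integration along ingoing rays gives $|\psi_v|\lesssim R^{\delta-1/2}$, so $|\phi_v|\lesssim R^{\delta-1}$. Then (3) and (4) give
$$|\mu_v|+|b_v|\lesssim R^{2\delta-1},\qquad|\partial_u\partial_v\log a|\lesssim R^{2\delta-2}.$$
Hence $|a_v|\lesssim R^{2\delta-1}$. Integrating from the axis, $a,b,\mu$ and $r/R$ differ from their axis values by $O(R^{2\delta})$. Therefore
$$|\Lambda-\Lambda_0|\lesssim R^{2\delta}.\tag{16}$$

**Step 3: one time derivative.** Choose $0<u_1<v_*<v_1$ with $(u_1,v_1)\in\mathcal D$ and $d=v_1-u_1$ small. The past of $(u_1,v_1)$ is a compact subset of $\mathcal D$. Write $C_1$ for constants that depend on the smooth norms of the solution there. The other constants in this step do not depend on $u_1,v_1$.

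On $\mathcal N=\mathcal D\cap\{u\ge u_1,\ v\le v_1\}$, where $R\le d$, put
$$X=\sup R^{-\delta}|Z_T|,\qquad Y=\sup\big(|a_T|+|b_T|+|\mu_T|\big).$$
Integrating $a_T$ from the axis gives $|r_T|\lesssim RY$. Hence
$$|\phi_T|\lesssim R^\delta(X+Y),\qquad|\Lambda_T|\lesssim Y+d^\delta X .$$
Differentiate (9) in $T$, and apply Lemma 8 and (16). This gives
$$X\le C_1+C(Y+d^\delta X).\tag{17}$$

By (8), $|\psi_{uvT}|\lesssim R^{\delta-3/2}(X+Y)$. Integrating from $u=u_1$, we obtain $|\phi_{vT}|\lesssim R^{\delta-1}(C_1+X+Y)$. So the $T$-derivatives of $bf$, $af$ and $M_v$ are all $O\big(R^{2\delta-1}(C_1+X+Y)\big)$.

Integrate the equation for $\partial_T\log a$ from $u=u_1$. Then integrate those for $\partial_T\log b$ and $M_T$ from the axis, where $b_T=a_T$ and $M_T=0$. The result is
$$Y\le C_1+Cd^{2\delta}(X+Y).\tag{18}$$
For small $d$, (17) and (18) bound $X$ and $Y$.

**Step 4: a Lipschitz bound.** Put $q=z_T+z_R+kz/R$. By (9),
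$$(\partial_R-\partial_T)(R^{1-k}q)=-R^{1-k}\Big[(2k-1)\frac{z_T}R+(\Lambda_0-\Lambda)\frac z{R^2}\Big].$$
The bracket is $O(R^{\delta-1}+R^{3\delta-2})=O(R^{-4/5})$, which is integrable. Integration along ingoing rays from $u=u_1$ bounds $q$ on $\mathcal N$.

Next integrate $(\partial_R+\partial_T)(R^kz)=R^kq$ from the axis. This gives $|z|\lesssim R$, and then $|z_R|\lesssim1$. Since $\phi=\sqrt{R/r}\,z$ and $|\partial(R/r)|\lesssim1/R$, the first derivatives of $\phi$ are bounded on $\mathcal D\cap\{v\le v_1\}$.

This set contains $\{t<t_+,\ r\le r_0\}$ for some $r_0>0$, which contradicts Lemma 5. Hence $t_+=\infty$.

## 5. Scattering and decay

From now on $t_+=\infty$ and $M_*=0$. In the arguments $(u,v)$, put
$$\varepsilon_L=m(L)+E-M(-L,L).$$
Then $\varepsilon_L\to0$ as $L\to\infty$. By monotonicity of $M$, the part $|u|\ge L$ of any slice $T=\text{const}$, or of any ingoing ray, carries energy at most $\varepsilon_L$.

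### Proof of Theorem 2(ii)

Integrate (3) along an ingoing ray, treating $|u|\le L$ separately. This gives
$$0\le\log2a\lesssim\varepsilon_L+L/v\qquad(v\ge2L).$$
So $a\to\frac12$ uniformly as $v\to\infty$. Integrating $r_v=a$ shows that $r/R\to1$ as $v\to\infty$, uniformly on each set $\{u\ge-L\}$. For $u>0$ we have $b(u,v)=a(u,u)(1+O(m(u)))$ and $\mu=1+O(m(u))$. This proves (ii).

### Proof of Theorem 2(i)

On a slice with $T\ge2L$, Cauchy–Schwarz gives
$$\int|\partial_RG(\phi)|\,dR\le\varepsilon_L+C\sqrt{L/T}.$$
Hence
$$\sup_R|\phi(T,R)|\to0.\tag{19}$$
In particular, for large $T$ we have $M_R\simeq R(\phi_T^2+\phi_R^2)+\phi^2/R$.

By (7), the limit $N(u)=\lim_{v\to\infty}\sqrt r\,\phi_u$ exists, and $\sqrt r\,\phi_u=N(u)+O(r^{-1/2})$. By (4) and Fatou's lemma, $N\in L^2(\mathbb R)$.

On the part $|u|\le L$ of a slice, (7) also gives
$$(\sqrt r\,\phi_v)(u,2T-u)=(\sqrt r\,\phi_v)(-L,2T-u)+O_L(1/T).$$
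This tends to zero in $L^2(-L,L)$, because the ray $u=-L$ carries finite energy. On the same part of the slice, $\int\phi^2dR/R=O(L/T)$. Letting $T\to\infty$ and then $L\to\infty$, we obtain
$$\int_0^\infty\Big(|\sqrt R\,\phi_T-N(T-R)|^2+|\sqrt R\,\phi_R+N(T-R)|^2+\frac{\phi^2}R\Big)dR\to0.\tag{20}$$

We now use the radial case of the radiation field theorem [7, Theorem 2.1]. For $n\ge3$ and $N\in L^2(\mathbb R)$, there is a radial finite-energy free wave $\Psi$ on $\mathbb R^{1+n}$ such that, as $T\to\infty$,
$$R^{(n-1)/2}\big(\Psi_T,\Psi_R,\Psi/R\big)-\big(N,-N,0\big)(T-R)\to0\quad\text{in }L^2(dR).$$
Take $n=2k+2$ and $\phi_{\rm lin}=R^k\Psi$. Then $\phi_{\rm lin}$ solves the equation in (i) and also satisfies (20). This proves (i).

### Proof of Theorem 2(iii)

Fix $0<\delta<\frac12$. By the proof of (ii), we can choose $u_1\ge1$ so that $C_\delta|\Lambda-\Lambda_0|\le\frac12$ for $u\ge u_1$.

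If the data are supported in $r\le L$, then $M=E$, and hence $\psi=0$, for $u\le-L$. On the strip $-L\le u\le u_1+1$, equation (8) gives, for large $v$,
$$|\psi_v(u,v)|\lesssim v^{-2}\sup_{-L\le u'\le u_1+1}|\psi(u',v)| .$$
By Gronwall's inequality, $|\psi|+v^2|\psi_v|\lesssim1$ on the strip.

For $u>0$, put $\tilde u=-1/u$, $\tilde v=-1/v$ and $\tilde R=(\tilde v-\tilde u)/2=R/(uv)$. Equation (8) keeps its form, with the same $\Lambda$.

Let $\chi(u)$ be smooth, vanish for $u\le u_1$, and equal 1 for $u\ge u_1+1$. The function $\tilde Z=\tilde R^{-1/2}\chi\psi e^{ik\theta}$ is locally $C^{1,1}$ in the cone $\tilde v<0$, and it vanishes in the far past. It solves (9) in the new variables, with the additional source
$$4\tilde R^{-1/2}\chi_{\tilde u}\psi_{\tilde v}e^{ik\theta}=O(\tilde R^{-1/2}).$$
This source is supported in $\tilde R\le1$. Apply Lemma 8 on $\tilde v\le-\varepsilon$, absorb the potential term, and let $\varepsilon\to0$. We get $|\tilde Z|\lesssim\tilde R^\delta$.

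Integrating (8) in $\tilde u$ as in Step 2, we find for $u\ge u_1+1$
$$|\psi|\lesssim\Big(\frac R{uv}\Big)^{\delta+1/2},\qquad|\psi_v|\lesssim v^{-2}\Big(\frac R{uv}\Big)^{\delta-1/2}.$$
Thus $|\phi|\lesssim v^{-1/2}u^{-\delta-1/2}$, and
$$m(u)\lesssim\int_u^\infty\big(\psi_v^2+\psi^2/R^2\big)dv\lesssim u^{-2-2\delta}.$$
Taking $\delta$ close to $\frac12$, and using the bound on the strip, proves (iii).

## 6. Geodesic completeness

Along a causal curve parametrized by $t$, define $w\ge0$ by
$$w^2=r\phi_u^2\frac{du}{dt}+r\phi_v^2\frac{dv}{dt}+\frac{\phi^2}r .$$

**Lemma 9.** *Along every future-directed causal curve, $\int^\infty w^2dt<\infty$.*

*Proof.* Take $h=\phi$ in (12), divide by $2r$, and add (10). The result is $d\alpha=-B\,dt\wedge dr$, where
$$\alpha=\frac{\psi_v^2}{2a}dv+\frac{\psi_u^2}{2b}du+\frac c2\Big(\frac{\phi^2}{4r}-f\Big)dt,$$
$$B=\frac c{r^2}\Big(\frac{g^2+\phi gg'}{2\mu^2}-\frac{\phi^2}4-\frac{\kappa g^2\phi^2}{4\mu^2}\Big).$$
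By (19) and $k^2/\mu^2\ge1$, there is $T_1$ such that $B\simeq\psi^2/R^3$ and $|g|\simeq|\phi|$ for $T\ge T_1$.

The form $\alpha$ vanishes on the axis. In $T\ge T_1$, its integrals over slices $T=\text{const}$ and over ingoing rays are bounded by the energy. Stokes' theorem on large triangles therefore gives
$$\iint_{T\ge T_1}\psi^2R^{-3}\,dR\,dT\lesssim1.\tag{21}$$

A causal curve projects to a graph $R=\rho(T)$ with $\rho$ 1-Lipschitz. Let $\mathcal S$ be the supremum of $\int(\psi_v^2dv+\psi_u^2du)$ over all such graphs $\rho:[T_1,T_2]\to[0,R_2]$. It is finite by smoothness. Stokes' theorem between a graph and the axis, together with (21), gives
$$\mathcal S\lesssim1+\sup_\rho\|\psi(T,\rho)/\rho\|_{L^2_T}^2.\tag{22}$$
Here the quotient is zero where $\rho=0$.

For $0<\lambda<1$, the graph of $\lambda\rho$ has $du,dv\ge(1-\lambda)\,dT$. So $\|\psi_R(T,\lambda\rho)\|_{L^2_T}^2\le2\mathcal S/(1-\lambda)$. Now average the identity
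$$\frac{\psi(T,\rho)}\rho=\frac{\psi(T,\lambda\rho)}\rho+\int_\lambda^1\psi_R(T,\lambda'\rho)\,d\lambda'$$
over $\lambda\in[1-\eta,1]$. Minkowski's inequality and (21) give
$$\|\psi(T,\rho)/\rho\|_{L^2_T}^2\lesssim\eta^{-1}+\eta\,\mathcal S .$$
For small $\eta$, this and (22) bound both quantities, uniformly in $T_2$ and $R_2$. The lemma follows, since $r\phi_v^2\lesssim\psi_v^2+\psi^2/r^2$, and likewise for $u$. ∎

Let $\Gamma(s)$ be a future-directed causal curve with acceleration $\mathcal F=\nabla_{\dot\Gamma}\dot\Gamma$. Put $\mathcal E=c\dot t=a\dot v+b\dot u$. The Christoffel symbols with three equal null indices are $\partial_v\log\Omega^2$ and $\partial_u\log\Omega^2$. Using (3) and (4), we find, off the axis,
$$\dot{\mathcal E}=\kappa r(\phi_u^2\dot u^2-\phi_v^2\dot v^2)+c\mathcal F^t,\tag{23}$$
$$\ddot r=-\kappa r(\phi_u^2\dot u^2+\phi_v^2\dot v^2)+2\kappa abf\,\dot u\dot v+\mu^2r\dot\theta^2+\mathcal F^r.\tag{24}$$

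Since $|dr/dt|\le1$, a causal curve on which $t$ is bounded has an endpoint. This holds for both $\mathbf g$ and $\bar{\mathbf g}$. So $t\to\infty$ along inextendible causal geodesics, and it suffices to prove $\int^\infty dt/\mathcal E=\infty$.

### Proof of Theorem 2(iv)

The axis is a complete geodesic, and any other geodesic meets it only at isolated times. With $\mathcal F=0$, (23) gives $|d\mathcal E/dt|\lesssim w^2\mathcal E$. By Lemma 9, $\mathcal E$ is bounded. This completes the proof of Theorem 2. ∎

### Proof of Theorem 4

Take a geodesic of $\bar{\mathbf g}$ with squared speed $-\sigma\le0$ and conserved $x^3$-momentum $p$. Writing $\xi$ for the other momenta, its mass shell is
$$\mathbf g^{-1}(\xi-p\mathsf A,\,\xi-p\mathsf A)+W=0,\qquad W=p^2e^{-4\gamma}+\sigma e^{-2\gamma}.$$
Multiply the affine parameter element by $e^{2\gamma}$, which is $\simeq1$ by (6). The projected curve then satisfies
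$$\mathbf g(\dot\Gamma,\dot\Gamma)=-W,\qquad\mathcal F=\pm p\,(\iota_{\dot\Gamma}d\mathsf A)^\sharp-\tfrac12\nabla W .$$

If $p=\sigma=0$, Theorem 2(iv) applies. Otherwise $W\simeq1$, and the relation
$$\mathcal E^2-\dot r^2=4ab\,\dot u\dot v=\mu^2(W+r^2\dot\theta^2)\tag{25}$$
gives $1+r|\dot\theta|\lesssim\sqrt{\dot u\dot v}$.

In the orthonormal polar frame, the $tr$ component of $d\mathsf A$ is $O(|\phi|/r)$. Its other two components, and also $W_t$ and $W_r$, are $O(|\phi_u|+|\phi_v|)$. Therefore
$$|\mathcal F^t|+|\mathcal F^r|\lesssim\mathcal E\frac{|\phi|}r+(|\phi_u|+|\phi_v|)\sqrt{\dot u\dot v}\lesssim\frac{\mathcal Ew}{\sqrt r}.$$
So $|d\mathcal E/dt|\lesssim w^2\mathcal E+w/\sqrt r$. By Lemma 9 and Gronwall's inequality, in either time direction,
$$\mathcal E(t')\lesssim\mathcal E(t)+\Big|\int_t^{t'}\frac{dt''}r\Big|^{1/2}.\tag{26}$$

Put $y=r\dot r/\mathcal E$, so that $\frac d{dt}(r^2/2)=cy$. By (23)–(25),
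$$\dot y\ge\mathcal E-W/\mathcal E-Cr\mathcal Ew^2-C\sqrt r\,w .$$
Use $\sqrt r\,w/\mathcal E\le rw^2+\mathcal E^{-2}$. For a large constant $\mathcal E_0$, we obtain
$$\frac{dy}{dt}\ge\frac{c_0}2-Crw^2\qquad\text{where }\mathcal E\ge\mathcal E_0.\tag{27}$$
Where $\mathcal E\ge\mathcal E_0$, the curve meets the axis only at isolated times, and $y$ is smooth across them.

Restrict to times so late that $\int w^2dt\le\varepsilon$, with $\varepsilon$ small. Suppose $\mathcal E\ge\mathcal E_0$ on $[t_1,t_2]$, and let $t_0$ minimize $r$ on this interval. We claim that
$$r(t)\gtrsim|t-t_0|\qquad\text{on }[t_1,t_2].\tag{28}$$
Take $t>t_0$; the other side is symmetric. If $r(t_0)\ge t-t_0$, the claim is clear. Otherwise $r\le2(t-t_0)$ on $[t_0,t]$. Since $y(t_0)\ge0$, integrating (27) twice gives
$$\tfrac12r(t)^2\ge\big(c_0^2/4-2C\varepsilon\big)(t-t_0)^2 .$$
This proves (28).

By (26) and (28), $\mathcal E\lesssim\mathcal E(t_1)+1$ on $[t_1,\frac{t_1+t_0}2]$, and $\mathcal E\lesssim\mathcal E(t_2)+1$ on $[\frac{t_0+t_2}2,t_2]$. Thus $\mathcal E\lesssim1$ on at least half of every late bounded component of $\{\mathcal E>\mathcal E_0\}$. If all components are bounded, then $\int^\infty dt/\mathcal E=\infty$.

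Otherwise $\mathcal E\ge\mathcal E_0$ on some $[t_1,\infty)$, and we let $t_2\to\infty$. If the minimizers $t_0$ are unbounded, then $\mathcal E$ is bounded. If they stay bounded, (28) gives $r\gtrsim t$ for large $t$, and (26) gives $\mathcal E\lesssim\sqrt{\log t}$. In both cases $\int^\infty dt/\mathcal E=\infty$. ∎
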